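\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{casethree}{Case $n+1=3$}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}
\allowdisplaybreaks

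\title[An additive index--area bound]{An additive index--area bound for the topology\\ of free boundary minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact Riemannian manifold of dimension between $3$ and $7$, with or without boundary. We show that the Betti numbers and the total curvature of a properly embedded free boundary minimal hypersurface of $M$ are bounded by a dimensional constant times its Morse index, plus a constant depending on $M$ times its area. If $M$ is closed, has positive Ricci curvature and has dimension between $4$ and $7$, they are bounded by an affine function of the index alone. This proves the Marques--Neves--Schoen conjecture for two-sided hypersurfaces in these dimensions.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we bound the topology of a free boundary minimal hypersurface $\Sigma^n$ in a compact Riemannian manifold $M^{n+1}$, with $3\le n+1\le7$, by the \emph{sum} of its Morse index $\ind(\Sigma)$ and its area $|\Sigma|$.

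When $M$ is closed and has positive Ricci curvature, a conjecture of Marques--Neves--Schoen (see \cite[Section 8]{Nev}) predicts that $b_1(\Sigma)\le C\ind(\Sigma)$ for embedded $\Sigma$, with $C=C(M,g)$. Harmonic one-forms yield bounds of this kind for special ambient metrics, both in the closed case \cite{Ros,Sav,ACS1} and in the case with boundary \cite{ACS2}.

For a general metric the area has to be taken into account. After the compactness and finiteness theorems of \cite{Sha,CKM}, Song \cite{Son} proved that a closed embedded minimal hypersurface with $|\Sigma|\le\Lambda$ has total Betti number at most $C_\Lambda(1+\ind(\Sigma))$. Cordero-Misteli and Franz \cite[Theorem 1.1]{CMF} obtained the free boundary version
\begin{equation}\label{eq:CMF}
\sum_{k=0}^nb_k(\Sigma)+\sum_{k=0}^{n-1}b_k(\partial\Sigma)\le C_\Lambda(1+\ind(\Sigma)).
\end{equation}
In both works $C_\Lambda$ is linear in $\Lambda$ if $n+1=3$. In higher dimension it comes from compactness arguments, which give no rate of growth in $\Lambda$.

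For closed surfaces in three-manifolds, Song conjectured that the product of area and index can be replaced by their sum. This was recently proved by Caniato \cite{Can}, who also settled the Marques--Neves--Schoen conjecture for orientable two-sided surfaces. His method rests on the Riemann--Roch and Gauss--Bonnet theorems, and he asks in \cite[Section 1.3]{Can} whether the additive bound holds for closed hypersurfaces when $4\le n+1\le7$. Our main theorem shows that it does, also in the presence of a boundary.

\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$ be a compact Riemannian manifold with (possibly empty) boundary, where $3\le n+1\le7$. There exist $C_n>0$, depending only on $n$, and $C_M>0$, depending only on $(M,g)$, with the following property.

If $\Sigma^n\subset M$ is a smooth, compact, properly embedded, free boundary minimal hypersurface with second fundamental form $A$, and $\F$ is any field, then
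\[
\sum_{k=0}^nb_k(\Sigma;\F)+\sum_{k=0}^{n-1}b_k(\partial\Sigma;\F)+\int_\Sigma|A|^n\le C_n\ind(\Sigma)+C_M|\Sigma|.
\]
\end{theorem}

Thus the right-hand side of \eqref{eq:CMF} improves to $C_n\ind(\Sigma)+C_M\Lambda$, where the coefficient of the index depends neither on the area nor on the ambient manifold. In positive Ricci curvature the area term can be absorbed.

\begin{theorem}\label{thm:ricci}
Let $(M^{n+1},g)$ be closed with positive Ricci curvature, where $4\le n+1\le7$. There exists $C=C(M,g)$ such that, for every smooth, closed, embedded minimal hypersurface $\Sigma\subset M$ and every field $\F$,
\[
\sum_{k=0}^nb_k(\Sigma;\F)+|\Sigma|+\int_\Sigma|A|^n\le C(1+\ind(\Sigma)).
\]
\end{theorem}

\begin{remark}
A two-sided $\Sigma$ as in Theorem~\ref{thm:ricci} has $\ind(\Sigma)\ge1$. Hence the Marques--Neves--Schoen inequality holds for it, and indeed for all of its Betti numbers.
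\end{remark}

\begin{remark}
The dependence on the area in Theorem~\ref{thm:main} cannot be sublinear, as unions of slices in a product $N^n\times S^1$ show. Moreover, for closed $M$ one has $\ind(\Sigma)\le C\int_\Sigma(1+|A|^n)$ by \cite{CT,EM}. So in that case $\ind(\Sigma)+|\Sigma|$ and $\int_\Sigma(1+|A|^n)$ are comparable, with constants depending only on $(M,g)$.
\end{remark}

\subsection{Idea of the proof}
In \cite{Son,CMF} the area enters through the number of sheets of $\Sigma$ in a ball, and through curvature estimates and compactness theorems. We use none of these. For $n\ge3$ the proof has three steps.

First, we find one very unstable function. We define $\sigma\ge\max\{1,|A|\}$ such that $u=\sigma^{(n-2)/2}$ satisfies
\[
\int_\Sigma\big(|\nabla u|^2-|A|^2u^2\big)\le-c\int_\Sigma\sigma^n+C|\Sigma|.
\]
For $n\le5$ this is the computation of Schoen--Simon--Yau \cite{SSY}, based on Simons' identity \cite{Sim}. For $n=6$ the exponent is outside their range, and we let $\sigma$ depend on $\nabla A$ as well. The integral identities needed are of the type introduced by Peng--Terng \cite{PT}. Divergence identities for $A$ and norms of vector-valued test functions also appear, for a different purpose, in the work of Hong--Li--Wang \cite{HLW}, whose results we do not use.

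Second, we show that an \emph{embedded} minimal hypersurface has only a bounded amount of instability at a given place and scale, however many sheets it has there. Where another sheet is very close, the width of the gap is almost a positive supersolution of the Jacobi equation. The remaining points are touched by an empty ball of definite size, so they have bounded area. To make this precise we use the two-point function of Andrews \cite{And} and Brendle \cite{Bre1,Bre2}, differentiated in directions adapted to thin gaps.

Third, we cut $u$ into pieces localized in position and scale. Each piece contributes at least $-C$ to the left-hand side above, so the number of unstable pieces is at least $c\int_\Sigma\sigma^n-C|\Sigma|$. As in \cite{GNY,Son}, disjointly supported unstable pieces bound the index from below. The Betti numbers are then controlled by the argument of Chern--Lashof \cite{CL}.

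\begin{casethree}
Here we follow instead Caniato's proof for closed surfaces \cite{Can}, to which we add the treatment of the boundary.
\end{casethree}

\subsection{Higher dimensions}
The assumption $n\le6$ is used only in the first step. For $n\ge7$ the Hardt--Simon foliations \cite{HS} contain smooth stable hypersurfaces of $\R^{n+1}$ with $\int|A|^n=\infty$, so that a local argument cannot bound the total curvature. We make no claim in those dimensions.

\subsection{Structure of the article}
Sections~\ref{sec:notation}--\ref{sec:fbmh} contain notation and preliminaries. The first two steps are carried out in Sections~\ref{sec:test} and~\ref{sec:stab}, which are independent of each other. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:ricci} in Section~\ref{sec:ricci}.

\section{Notation}\label{sec:notation}

Properly embedded means embedded with $\partial\Sigma=\Sigma\cap\partial M$. We denote by $\nu$ a local unit normal to $\Sigma$, with $\nabla\nu=-A$, and we identify symmetric $2$-tensors with endomorphisms. Integrals are over $\Sigma$ unless otherwise indicated. We write $t$ for the last coordinate of $\R^{n+1}$, and $\R^{n+1}_+=\{t\ge0\}$. All decimal numbers are exact.

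Unless we say otherwise, $C$ and the constants implicit in $O(\cdot)$ depend only on $n$ and may change from line to line. The following constants keep their value.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|ll|}
\hline
$C_{PU}$ & Partition of Unity, Lemma~\ref{lem:partition}\\
$c_{TF}$, $C_{TF}$ & Test Function, Proposition~\ref{prop:test}\\
$C_{AS}$ & Almost Stability, Proposition~\ref{prop:stab}\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries from differential geometry}

\subsection{Total curvature and Betti numbers}

\begin{lemma}[cf. \cite{CL}]\label{lem:CL}
Let $\Sigma^n\subset\R^N$ be a compact submanifold with boundary, and suppose that a function $\sigma$ bounds the second fundamental forms of $\Sigma$ and of $\partial\Sigma$ in $\R^N$. Then, for every field $\F$,
\[
\sum_kb_k(\Sigma;\F)+\sum_kb_k(\partial\Sigma;\F)\le C(n,N)\Big(\int_\Sigma\sigma^n+\int_{\partial\Sigma}\sigma^{n-1}\Big).
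\]
\end{lemma}
\begin{proof}
By Sard's theorem, for almost every $e\in S^{N-1}$ the height function $\ip{\cdot}{e}$ on $\Sigma$ is Morse, has no critical point on $\partial\Sigma$, and restricts to a Morse function on $\partial\Sigma$. Let $m_1(e)$ and $m_2(e)$ count the critical points of the function and of its restriction. By the Morse inequalities (see \cite{Lau} for manifolds with boundary), the left-hand side is at most $m_1(e)+2m_2(e)$. Now average over $e$, using the area formula for the Gauss maps of the two unit normal bundles. Their Jacobians are at most $\sigma^n$ and $\sigma^{n-1}$.
\end{proof}

\subsection{Semiconvex functions}
A locally semiconvex function $f$ is locally Lipschitz and has a second order Taylor expansion almost everywhere. Its distributional Hessian is the sum of this pointwise Hessian $\nabla^2f$ and of a nonnegative measure (see \cite[Sections 6.3--6.4]{EG}).

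\begin{lemma}\label{lem:integrate}
Let $U$ be a manifold without boundary, with a $C^{1,1}$ metric. On $U$, let $f$ be locally semiconvex, let $v$ be Lipschitz with compact support, let $a$ be a locally Lipschitz symmetric $2$-tensor, and let $P,\Gamma\ge0$ be measurable and locally bounded. Assume that, for some $\delta\in(0,\frac1{10})$, almost everywhere on $\{v\ne0\}$ we have
\[
|a-\Id|\le\delta,\qquad|\dv a|\le\delta(\Gamma+|\nabla f|),\qquad\ip{a}{\nabla^2f}\ge P+|\nabla f|^2-\delta(\Gamma^2+|\nabla f|^2).
\]
Then $\int_UPv^2\le(1+10\delta)\int_U|\nabla v|^2+2\delta\int_U\Gamma^2v^2$.
\end{lemma}
\begin{proof}
Since $v^2a\ge0$, we have $\int_Uv^2\ip a{\nabla^2f}\le-\int_U\ip{\dv(v^2a)}{\nabla f}$. Therefore
\[
\int_UPv^2+(1-3\delta)\int_Uv^2|\nabla f|^2\le2(1+\delta)\int_U|v||\nabla v||\nabla f|+2\delta\int_U\Gamma^2v^2.
\]
We conclude by Young's inequality, because $(1+\delta)^2/(1-3\delta)\le1+10\delta$.
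\end{proof}

\subsection{Trace-free tensors}\label{sec:algebra}
If $h$ is a symmetric trace-free $3$-tensor on $\R^n$ and $e$ is a unit vector, the refined Kato inequality of \cite{SSY} states that
\begin{equation}\label{eq:kato}
|h(e,\cdot,\cdot)|^2\le\tfrac n{n+2}|h|^2.
\end{equation}

In the rest of this subsection $n=6$. Given a symmetric $2$-tensor $Y$, let $g\circ Y$ be the symmetric $4$-tensor obtained by summing the six terms of the form $g_{ij}Y_{kl}$. We mark trace-free parts with a circle. A symmetric $4$-tensor $U$ with trace $Y_{ij}=\sum_kU_{ijkk}$ satisfies
\begin{equation}\label{eq:tracefree}
U^\circ=U-\tfrac1{10}\,g\circ Y^\circ-\tfrac{\tr Y}{96}\,g\circ g,\qquad|U^\circ|^2=|U|^2-\tfrac35|Y^\circ|^2-\tfrac1{16}(\tr Y)^2.
\end{equation}
The symmetrization $U$ of $h\otimes e$ has $|U|^2=\frac14|h|^2+\frac34|h(e,\cdot,\cdot)|^2$ and $Y=\frac12h(e,\cdot,\cdot)$. Hence $|U^\circ|^2\le0.7|h|^2$ by \eqref{eq:kato}. Writing $(W\cdot h)_l=\sum W_{ijkl}h_{ijk}$, we deduce that
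\begin{equation}\label{eq:kato2}
|W\cdot h|^2\le0.7\,|W|^2|h|^2\quad\text{for every symmetric trace-free $4$-tensor $W$.}
\end{equation}

Now let $A=\operatorname{diag}(\kappa_1,\dots,\kappa_6)$ be trace-free, and set
\begin{gather*}
f_j=\sum_i\kappa_i^j,\qquad S=f_2,\qquad m=Sf_4-f_3^2\ge0,\qquad p^{(j)}_l=\sum_i\kappa_i^jh_{iil},\qquad p=p^{(1)},\\
\cA=\sum_{i,j,k}\kappa_i^2h_{ijk}^2,\qquad\cB=\sum_{i,j,k}\kappa_i\kappa_jh_{ijk}^2,\qquad V_l=(5.46\,S-2\kappa_l^2)p_l+\kappa_lp_l^{(2)}+0.2\,p^{(3)}_l.
\end{gather*}
The symmetrization of $A\otimes A^2$ has squared norm $\frac16(Sf_4+f_3^2+4f_6)$ and trace $\frac16(SA+4A^3)$. By \eqref{eq:tracefree}, its trace-free part $\Psi$ satisfies
\begin{align}
|\Psi|^2&=\tfrac1{60}\big(-S^3+2Sf_4+24f_6+11f_3^2\big),\label{eq:Psi}\\
(\Psi\cdot h)_l&=\tfrac12\big(\kappa_l^2p_l+\kappa_lp_l^{(2)}\big)-0.05\,Sp_l-0.2\,p_l^{(3)}.\label{eq:Psih}
\end{align}

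\begin{lemma}\label{lem:algebra}
With this notation, the following inequalities hold.
\begin{enumerate}[label=\normalfont(\roman*)]
\item $0.7\big(0.95\,S^3-0.4\,Sf_4+2.1\,m+|\Psi|^2\big)\le0.775\,S^3+\frac{10}9m$.
\item $|V|^2\le2.78\,S^2\big(3S|h|^2+3.3|p|^2-\frac{10}9(\cA-2\cB)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By homogeneity we may assume $S=1$.

(i) The second derivative of $\frac1{30}\prod_i(x-\kappa_i)$ is $x^4-\frac15x^2-\frac{f_3}{15}x+\frac{1-2f_4}{120}$. Its roots are real and sum to zero, so they can be written as $a+b+c$, $a-b-c$, $-a+b-c$, $-a-b+c$. Let $e_1,e_2,e_3$ be the elementary symmetric functions of $a^2,b^2,c^2$. Comparing coefficients, we find $e_1=\frac1{10}$, $e_3=\frac{f_3^2}{14400}$ and $e_1^2-4e_2=\frac{1-2f_4}{120}$. Schur's inequality $e_1^3-4e_1e_2+9e_3\ge0$ then reads $8f_4-3f_3^2\le4$, that is, $f_4\le0.8-0.6m$.

Next, $\sum_{i\ne j}\kappa_i^2\kappa_j^2(\kappa_i+\kappa_j)^2\ge0$ gives $2f_6\le f_4+f_3^2$. By \eqref{eq:Psi}, the left-hand side of (i) is thus at most
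\[
\tfrac{0.7}{60}(56+13f_4+103m)\le\tfrac{0.7}{60}(66.4+95.2m)\le0.775+\tfrac{10}9m.
\]

(ii) The components of $h$ with three distinct indices do not appear in $V$ or $p$. They contribute nonnegatively to the right-hand side, since $\kappa_i^2-2\kappa_i\kappa_j\le2$. Fix $l$ and put
\[
b=\kappa_l,\qquad\tau=b^2\in[0,\tfrac56],\qquad d_i=h_{iil},\qquad z_i=\kappa_i-\tfrac b4,\qquad s_i=bz_i.
\]
Collecting the terms which contain the $d_i$, we see that it suffices to prove
\begin{equation}\label{eq:onel}
V_l^2\le2.78\Big(3.3\,p_l^2+\sum_i\omega_id_i^2\Big),\qquad\omega_l=3+\tfrac{10}9\tau,\quad\omega_i=9+\tfrac{40}9s_i\ \ (i\ne l).
\end{equation}
For $i\ne l$, the Cauchy--Schwarz inequality for the four remaining eigenvalues gives
\begin{equation}\label{eq:ellipse}
q_i:=5\kappa_i^2+2b\kappa_i+5b^2\le4.
\end{equation}
The quadratic forms $0.16q_i+s_i$ and $0.0675q_i-s_i$ in $(\kappa_i,b)$ are positive definite. Hence $-0.64\le s_i\le0.27$, and in particular $\omega_i>0$. Since $\sum_id_i=0$, we can write
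\[
V_l=\alpha p_l+\sum_iz_iR_id_i,\qquad\alpha=1.62+\tfrac9{16}\tau,\qquad R_i=3.84-2.3\tau+1.05\,b\kappa_i+0.2\kappa_i^2.
\]
By Cauchy--Schwarz, \eqref{eq:onel} follows once we show that
\[
\Theta:=\frac{\alpha^2}{3.3}+\sum_i\frac{z_i^2R_i^2}{\omega_i}\le2.78.
\]

For $i\neq l$, \eqref{eq:ellipse} gives $0<R_i\le4-2.25\tau+0.97s_i$. The function $s\mapsto(4-2.25\tau+0.97s)^2/(9+\frac{40}9s)$ is convex on $[-0.64,0.27]$, and its values at the two endpoints are at most
\[
\rho_-=\frac{(3.38-2.25\tau)^2}{6.15}\qquad\text{and}\qquad\rho_+=\frac{(4.262-2.25\tau)^2}{10.2}.
\]
Moreover $0.02+0.24\tau-(\rho_+-\rho_-)\ge0.096-0.353\tau+0.326\tau^2>0$. Therefore
\[
\frac{R_i^2}{\omega_i}\le\rho_-+(0.02+0.24\tau)\,\frac{s_i+0.64}{0.91}\qquad(i\ne l).
\]
The five numbers $y_i=\kappa_i+\frac b5=z_i+\frac9{20}b$, $i\ne l$, have sum zero and sum of squares $\vartheta=1-1.2\tau$. Okumura's inequality \cite{Oku} states that $|\sum y_i^3|\le\frac3{\sqrt{20}}\vartheta^{3/2}$, whence $b\sum y_i^3\le\vartheta(0.375\tau+0.3\vartheta)$. It follows that $\sum_{i\ne l}z_i^2=1-\frac3{16}\tau$ and
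\[
\sum_{i\ne l}z_i^2s_i=b\sum y_i^3-1.35\,\tau\vartheta-5\big(\tfrac9{20}\big)^3\tau^2\le0.3-1.695\tau+1.15\tau^2.
\]
Consequently $\Theta\le\Theta_1+\Theta_2/0.91$, where
\begin{align*}
\Theta_1&=\frac{\alpha^2}{3.3}+\big(1-\tfrac3{16}\tau\big)\rho_-+\frac{0.50625\,\tau(3.84-1.05\tau)^2}{\tau+2.7},\\
\Theta_2&=(0.02+0.24\tau)(0.94-1.815\tau+1.15\tau^2).
\end{align*}
The first two terms of $\Theta_1$ add up to at most $2.653-2.269\tau+1.383\tau^2-0.154\tau^3$, so that
\begin{align*}
(\tau+2.7)(2.725-\Theta_1)&\ge0.194-1.267\tau+2.617\tau^2-1.53\tau^3\\
&=1.53(1-\tau)\big(\tau-\tfrac13\big)^2+\big(0.024-0.077\tau+0.067\tau^2\big).
\end{align*}
The last quadratic has negative discriminant, hence $\Theta_1\le2.725$. Finally, on $[0,\frac56]$,
\[
\Theta_2\le\Theta_2+0.276\big(\tfrac56-\tau\big)\big(\tau-\tfrac13\big)^2\le0.0444+0.0053\tau+0.0014\tau^2\le0.05.
\]
Thus $\Theta\le2.725+0.05/0.91<2.78$.
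\end{proof}

\section{Setting and choice of parameters}\label{sec:setting}

From now on $(M,g)$ and $\Sigma$ are as in Theorem~\ref{thm:main}. Let $\eps>0$ be a small parameter, which will be fixed in Section~\ref{sec:proof} in terms of $n$ alone. The Betti numbers, the index and $\int|A|^n$ are invariant under scaling. We may therefore multiply $g$ by a large constant, depending on $(M,g)$ and $\eps$, and assume the following.
\begin{enumerate}[label=\normalfont(S\arabic*)]
\item\label{S1} There is a vector field $Z$ with $|Z|\le1$ which is the outward unit normal along $\partial M$. The curvature tensor of $M$ and $\nabla Z$, together with their first two covariant derivatives, have norm at most $\eps$.
\item\label{S2} Around each point of $M$, with coordinates $x_0$, there is a chart onto $\{x\in\R^{n+1}_+:|x-x_0|<1/\eps\}$ in which $\|g-g_{\mathrm{Eucl}}\|_{C^3}\le\eps$. In this chart $\partial M$ corresponds to $\{t=0\}$ and is $g$-orthogonal to $\partial_t$.
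\item\label{S3} $M$ is isometrically embedded in $\R^N$, $N=N(n)$, with second fundamental form of norm at most $1$.
\end{enumerate}
For \ref{S2} one uses Fermi coordinates near $\partial M$ and translated normal coordinates elsewhere, while \ref{S3} follows from Nash's theorem. These properties persist if $g$ is enlarged further. The domain of each chart is simply connected, so $\Sigma$ is two-sided and orientable in it (cf. \cite{Sam}).

\begin{lemma}\label{lem:partition}
There is $C_{PU}=C_{PU}(n)$ with the following property. For every $0<\rho\le1/(100\eps)$ there are finitely many smooth functions $\chi_j$ on $M$, supported in balls $B_j$ of radius $\rho$, such that $\sum_j\chi_j^2=1$ and $\sum_j|\nabla\chi_j|^2\le C\rho^{-2}$. Moreover, the $B_j$ can be divided into $C_{PU}$ families of pairwise disjoint balls.
\end{lemma}
\begin{proof}
Center the balls at a maximal $\rho/2$-separated set. By \ref{S2} and comparison of volumes, each ball meets at most $C$ others, so a greedy colouring gives the families. Take standard cutoffs $\tilde\chi_j$ equal to $1$ on $\frac12B_j$ and divide them by $(\sum_j\tilde\chi_j^2)^{1/2}$.
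\end{proof}

\section{Preliminaries on free boundary minimal hypersurfaces}\label{sec:fbmh}

\subsection{Trace inequality and second variation}
The outward conormal of $\Sigma$ is $Z$, and $\Sigma$ has zero mean curvature. The divergence theorem for $\varphi Z$ thus gives, for every Lipschitz $\varphi\ge0$,
\begin{equation}\label{eq:trace}
\int_{\partial\Sigma}\varphi\le C\int(\varphi+|\nabla\varphi|).
\end{equation}
The second variation of area in the direction $v\nu$ is
\[
Q(v)=\int\big(|\nabla v|^2-(|A|^2+\Ric(\nu,\nu))v^2\big)-\int_{\partial\Sigma}\ip{\nabla_\nu Z}{\nu}v^2.
\]
The index of $\Sigma$ is the largest dimension of a space of normal sections (smooth or, equivalently, Lipschitz) on which $Q$ is negative definite. By \eqref{eq:trace}, for $v$ supported in a chart,
\begin{equation}\label{eq:Q}
Q(v)\le\int\big(|\nabla v|^2-|A|^2v^2\big)+C\eps\int\big(|\nabla v|^2+v^2\big).
\end{equation}

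\subsection{The second fundamental form at the boundary}
Write $h_{ijk}=\nabla_kA_{ij}$. By the Codazzi equation and Simons' identity \cite{Sim},
\begin{equation}\label{eq:simons}
h=h^\circ+O(\eps),\qquad\Delta A=-|A|^2A+O\big(\eps(1+|A|)\big),
\end{equation}
where $h^\circ$ is the symmetric trace-free part of $h$.

Along $\partial\Sigma$ we use orthonormal frames with $e_n=Z$, and Greek indices run from $1$ to $n-1$. We call a component of $A$ or $h$ \emph{odd} if it carries the index $n$ an odd number of times. Once the positions of the index $n$ are fixed, the components form a tensor on $\partial\Sigma$.

\begin{lemma}\label{lem:boundary}
The second fundamental form of $\partial\Sigma$ in $\Sigma$ is $O(\eps)$, and $A_{\alpha n}=\ip{\nabla_\alpha Z}{\nu}=O(\eps)$. The odd components of $h$ are $O(\eps(1+|A|))$, and their covariant derivatives on $\partial\Sigma$ are $O(\eps(1+|A|^2+|h|))$.
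\end{lemma}
\begin{proof}
The first claim holds because $Z$ is the conormal, and the second follows by differentiating $\ip Z\nu=0$. Differentiating once more along $\partial\Sigma$ expresses $h_{\alpha n\beta}$ as a sum of contractions of $\nabla^2Z$ and of $\nabla Z\otimes A$ with $\nu$ and $Z$. By the Codazzi equation $h_{\alpha\beta n}-h_{\alpha n\beta}$ is a component of the ambient curvature, and $h_{nnn}=-\sum_\alpha h_{\alpha\alpha n}$ by minimality. These formulas, their tangential derivatives and \ref{S1} give the remaining claims.
\end{proof}

\section{The unstable test function}\label{sec:test}

In this section $3\le n\le6$. Embeddedness plays no role here.

\begin{definition}
We set $\sigma=(1+|A|^2)^{1/2}$ if $n\le5$, and $\sigma=(1+2.78|A|^4+|\nabla A|^2)^{1/4}$ if $n=6$. In both cases we define
\[
u=\sigma^{(n-2)/2},\qquad E=\int\big(\sigma^n+\sigma^{n-4}(|\nabla\sigma|^2+|\nabla A|^2)\big).
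\]
\end{definition}
Observe that $\sigma$ is smooth and $\sigma\ge\max\{1,|A|\}$. By \eqref{eq:trace},
\begin{equation}\label{eq:bdryE}
\int_{\partial\Sigma}\sigma^{n-1}\le CE.
\end{equation}

\begin{proposition}\label{prop:test}
There are $c_{TF},C_{TF}>0$ depending only on $n$ such that, if $\eps$ is small in terms of $n$, then
\[
\int\big(|\nabla u|^2-|A|^2u^2\big)\le-c_{TF}E+C_{TF}|\Sigma|.
\]
\end{proposition}

The vector fields below do not depend on the sign of $\nu$, so they are globally defined.

\begin{proof}[Proof for $3\le n\le5$]
As in \cite{Ede}, we correct $A$ at the boundary. Let
\[
B(\xi,\xi')=-\ip{\nabla_\xi Z}\nu\ip Z{\xi'}-\ip{\nabla_{\xi'}Z}\nu\ip Z\xi.
\]
Then $B=O(\eps)$, $\nabla B=O(\eps\sigma)$, and $(A+B)_{\alpha n}=0$ on $\partial\Sigma$. By Lemma~\ref{lem:boundary}, the vector field $X_k=\sigma^{n-4}\sum_{i,j}(A+B)_{ij}h_{ijk}$ has $X_n=O(\eps\sigma^{n-2})$ on $\partial\Sigma$. By \eqref{eq:simons},
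\[
\dv X=\sigma^{n-4}\big(|h|^2+(n-4)|\nabla\sigma|^2-|A|^4\big)+O(\eps)\big(\sigma^n+\sigma^{n-4}|h|^2\big).
\]
Put $I_1=\int\sigma^{n-4}|A|^4$, $I_2=\int\sigma^{n-4}|\nabla\sigma|^2$ and $I_3=\int\sigma^{n-4}|h|^2$. The divergence theorem with \eqref{eq:bdryE}, and the inequality \eqref{eq:kato}, give respectively
\[
I_3+(n-4)I_2=I_1+O(\eps)E,\qquad\big(1+\tfrac2n\big)I_2\le I_3+C\eps E.
\]
Hence $\frac{(n-1)(n-2)}nI_2\le I_1+C\eps E$. Since $\sigma^n\le C(1+\sigma^{n-4}|A|^4)$, it follows that $E\le C(I_1+|\Sigma|)$ for small $\eps$. Moreover,
\[
\int|\nabla u|^2=\frac{(n-2)^2}4I_2\le\frac{n(n-2)}{4(n-1)}I_1+C\eps E\le\frac{15}{16}I_1+C\eps E,
\]
whereas $\int|A|^2u^2\ge I_1$. The claim follows.
\end{proof}

\begin{proof}[Proof for $n=6$]
We use the notation of Section~\ref{sec:algebra}, in a frame that diagonalizes $A$ at the point under consideration. Let $T_{ijkl}=\nabla_lh_{ijk}$ and $E'=\int(\sigma^6+|T|^2)$, so that $E\le CE'$. We write $F_1\simeq F_2$ if $\int(F_1-F_2)=O(\eps)E'$. Replacing $h$ by $h^\circ$ does not affect any of these relations.

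\emph{Step 1: decomposition of $T$.} Put $c_{ik}=(\kappa_i-\kappa_k)\kappa_i\kappa_k$. Up to errors $O(\eps\sigma)$, the Gauss, Codazzi and Ricci equations say the following. The tensor $T$ is symmetric and trace-free in its first three indices, and the only nonzero components of $T_{ijkl}-T_{ijlk}$ are those given by $T_{ikik}-T_{ikki}=c_{ik}$.

Let $N$ be the tensor, symmetric in its first three indices, whose only nonzero components are given by $N_{iikk}=\frac12c_{ik}$. Then $N-\frac S{20}g\circ A$ solves these linear equations exactly. Hence
\begin{equation}\label{eq:T}
T=W+N-\tfrac S{20}\,g\circ A+O(\eps\sigma)
\end{equation}
with $W$ symmetric and trace-free. The symmetrization of $N$ vanishes, so the three terms are mutually orthogonal. We also have $\sum c_{ik}^2=2m$, $|N|^2=1.5\,m$ and $|\frac S{20}g\circ A|^2=0.15\,S^3$.

\emph{Step 2: integral identities.} Note that $p^{(j)}=\nabla f_{j+1}/(j+1)$, and define
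\[
X_l=\sum_{i,j,k}\big(h_{ijk}\nabla_kh_{ijl}-h_{ijl}\nabla_kh_{ijk}\big).
\]
Up to errors $O(\eps)(\sigma^6+|T|^2)$, we compute
\begin{align*}
\dv(Sp)&=S|h|^2+2|p|^2-S^3,\\
\dv p^{(3)}&=2\cA+\cB-Sf_4,\\
\dv(Ap^{(2)})&=2\cB+\textstyle\sum T_{kkii}\kappa_i\kappa_k^2,\\
\dv(A^2p)&=\cA+|p|^2+\textstyle\sum T_{iikk}\kappa_i\kappa_k^2=\cA+|p|^2-m+\sum T_{kkii}\kappa_i\kappa_k^2,\\
\dv X&=\textstyle\sum T_{ijkl}T_{ijlk}-|\Delta A|^2+\sum h_{ijk}[\nabla_l,\nabla_k]h_{ijl}\\
&=(|T|^2-2m)-S^3+(2\cB-\cA-2|p|^2).
\end{align*}

We claim that each of these five fields has flux $O(\eps)\int_{\partial\Sigma}\sigma^4$ through $\partial\Sigma$. In the frames of Lemma~\ref{lem:boundary}, the conormal components of the first four are sums of products of three components of $A$ and one of $h$. Each product contains an odd component, so it is $O(\eps\sigma^4)$. In $X_n$ the terms with $k=n$ cancel, leaving $\sum(h_{ij\alpha}\nabla_\alpha h_{ijn}-h_{ijn}\nabla_\alpha h_{ij\alpha})$. Up to $O(\eps|h|^2)$ we may replace $\nabla_\alpha$ by the covariant derivative of $\partial\Sigma$. In each product exactly one of the two components of $h$ is odd. Integrating by parts on $\partial\Sigma$ so that the derivative falls on it, we obtain the claim from Lemma~\ref{lem:boundary}.

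By \eqref{eq:bdryE} the fluxes are $O(\eps)E'$, and we conclude that
\begin{gather}
S|h|^2+2|p|^2\simeq S^3,\qquad\cA-2\cB+|p|^2\simeq m,\qquad|T|^2\simeq S^3+3m+|p|^2,\label{eq:ids}\\
\textstyle\sum T_{kkii}\kappa_i\kappa_k^2\simeq-2\cB\simeq-0.4\,Sf_4+0.8\,m-0.8|p|^2.\label{eq:ids2}
\end{gather}
The Lipschitz field $|h|p$ also has flux $O(\eps)E'$, and its divergence is $|h|^3+O(S|h|^2+|T|^2)$. Together with \eqref{eq:ids}, this shows that for small $\eps$
\begin{equation}\label{eq:Eprime}
E'\le C\int(1+S^3).
\end{equation}

\emph{Step 3: the gradient of $u$.} By \eqref{eq:T}, \eqref{eq:ids} and \eqref{eq:ids2}, we have $|W|^2\simeq0.85\,S^3+1.5\,m+|p|^2$ and
\begin{align*}
\ip W\Psi=\textstyle\sum W_{kkii}\kappa_i\kappa_k^2&\simeq\textstyle\sum T_{kkii}\kappa_i\kappa_k^2-0.5\,m+0.05\,S^3+0.2\,Sf_4\\
&\simeq0.05\,S^3-0.2\,Sf_4+0.3\,m-0.8|p|^2.
\end{align*}
Therefore
\begin{equation}\label{eq:WPsi}
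|W+\Psi|^2\simeq0.95\,S^3-0.4\,Sf_4+2.1\,m+|\Psi|^2-0.6|p|^2.
\end{equation}
Since $u^2=1+2.78\,S^2+|h|^2$, we have $u\nabla u=T\cdot h+5.56\,Sp$. For symmetric trace-free $h$ one has $(N\cdot h)_l=1.5(\kappa_lp_l^{(2)}-\kappa_l^2p_l)$ and $(g\circ A)\cdot h=3p$. Using \eqref{eq:Psih} and \eqref{eq:T}, we get
\[
u\nabla u=(W+\Psi)\cdot h^\circ+V+O(\eps)(\sigma^3+|T|),
\]
where $V$ is computed from $A$ and $h^\circ$. As $u^2\ge|h^\circ|^2+2.78\,S^2$ and $u\ge1$, the inequality \eqref{eq:kato2} and Cauchy--Schwarz give
\[
|\nabla u|^2\le0.7|W+\Psi|^2+\frac{|V|^2}{2.78\,S^2}+C\eps(\sigma^6+|T|^2),
\]
the quotient being read as $0$ where $S=0$. We now apply \eqref{eq:WPsi} and Lemma~\ref{lem:algebra}, and then \eqref{eq:ids}, to obtain
\begin{align*}
\int|\nabla u|^2&\le\int\Big(0.775\,S^3+3S|h|^2+2.88|p|^2+\tfrac{10}9(m-\cA+2\cB)\Big)+C\eps E'\\
&\le\int\big(0.775\,S^3+3S|h|^2+4|p|^2\big)+C\eps E'\\
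&\le\int\big(2.775\,S^3+S|h|^2\big)+C\eps E'.
\end{align*}
Hence $\int(|\nabla u|^2-Su^2)\le-0.005\int S^3+C\eps E'$, and \eqref{eq:Eprime} completes the proof.
\end{proof}

\section{Almost stability of embedded hypersurfaces}\label{sec:stab}

The next proposition is where embeddedness is needed. Its constant does not depend on the area of $\Sigma$.

\begin{proposition}\label{prop:stab}
Given $\eta\in(0,1)$ and $R\ge1$, there is $C_{AS}=C_{AS}(n,\eta,R)$ such that the following holds if $\eps$ is small in terms of $n,\eta,R$. Let $0<r\le1$, and let $v$ be a Lipschitz function on $\Sigma$, supported in a ball of $M$ of radius $Rr$, with $|A|\le1/r$ on $\supp v$. Then
\[
\int|A|^2v^2\le(1+\eta)\int|\nabla v|^2+\eta\int\big(r^{-2}+r^2|\nabla A|^2\big)v^2+C_{AS}\,r^{n-2}\sup v^2.
\]
\end{proposition}

The proof takes up this section. By scaling we may assume $r=1$, and it suffices to obtain the inequality with $C\eta$ in place of $\eta$. We work in the chart \ref{S2} around the center of the ball. On $\supp v$, passing from $g$ to the Euclidean metric changes the induced metric and $A$ by $O(\eps)$, and changes $1+|\nabla A|$ by a bounded factor. We may therefore prove the inequality for the Euclidean quantities. \emph{In the rest of the section, $\nu$, $A$, $H=\tr A$, norms, derivatives and integrals are Euclidean.} In particular $|A|<2$ on $\supp v$.

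If $E_1,\dots,E_n$ is a $g$-orthonormal basis of $T_x\Sigma$, minimality reads
\begin{equation}\label{eq:minimal}
\sum_iA(E_i,E_i)=F(x,\nu).
\end{equation}
Here $F$ is a contraction of the Christoffel symbols of $g$. It is odd in $\nu$, and both $|F|$ and its Lipschitz constant are at most $C\eps$. Thus $H=O(\eps)$ on $\supp v$. The free boundary condition says that $\nu_t:=\ip\nu{\partial_t}$ vanishes on $\partial\Sigma$.

\subsection{Removing the points almost tangent to the boundary}
We first show that, for some $s=s(n,\eta)\in(0,1)$, we may assume
\begin{equation}\label{eq:notangent}
v=0\quad\text{on }\{t\le s^2,\ |\nu_t|\ge\tfrac12\}.
\end{equation}
Put $\|v\|^2=\int(|\nabla v|^2+v^2)$ and $\varphi=\nu_tv$. On $\Sigma$ we have $\nabla^2t=\nu_tA$ and $\nabla\nu_t=-A\nabla t$. Hence $\|\varphi\|\le C\|v\|$, and $\varphi=0$ on $\partial\Sigma$. For any $s\in[\eps,1]$, integrating the divergence of $\varphi^2\nabla t/(t+s)$ and using Young's inequality, we get
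\begin{equation}\label{eq:hardy}
\int\frac{\varphi^2|\nabla t|^2}{(t+s)^2}\le C\|v\|^2.
\end{equation}
The Codazzi equation gives $\dv(A\nabla t-H\nabla t)=\nu_t(|A|^2-H^2)$. We multiply this by $s\nu_t\varphi^2/(t+s)$ and integrate by parts. By \eqref{eq:hardy},
\[
\int\frac{s\,\nu_t^4}{t+s}|A|^2v^2\le C\eps^2\|v\|^2+Cs\int\Big(\frac{|\varphi||\nabla t|}{t+s}\big(|\varphi|+|\nabla\varphi|\big)+\frac{\varphi^2|\nabla t|^2}{(t+s)^2}\Big)\le Cs\|v\|^2.
\]
So the integral of $|A|^2v^2$ over $\{t\le s,\ |\nu_t|\ge\frac14\}$ is at most $Cs\|v\|^2$.

Let $\zeta=1-\psi(|\nu_t|)\chi(t)$. Here $\psi$ is $0$ on $[0,\frac14]$, is $1$ on $[\frac12,1]$ and is affine in between, while $\chi$ is $1$ on $[0,s^2]$, is $0$ on $[s,\infty)$ and is affine in $\log t$ in between. Then $|\chi'|\le2/(|\log s|(t+s^2))$. If $\eps\le s^2$, the previous estimate and \eqref{eq:hardy} with $s^2$ in place of $s$ give
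\[
\int\big(|\nabla\zeta|^2+(1-\zeta^2)|A|^2\big)v^2\le C\big(s+|\log s|^{-2}\big)\|v\|^2.
\]
Fix $s$ so that the right-hand side is at most $\eta^2\|v\|^2$. Then $\int|A|^2v^2\le\int|A|^2(\zeta v)^2+\eta\|v\|^2$ and $\int|\nabla(\zeta v)|^2\le\int|\nabla v|^2+3\eta\|v\|^2$. We may thus replace $v$ by $\zeta v$, which satisfies \eqref{eq:notangent}.

\subsection{The inscribed radius}
Let $x\mapsto x^*$ be the reflection in $\{t=0\}$, and let $\Sigma^*$ be the union of $\Sigma$ (within the chart) with its reflection. Since $\Sigma$ is properly embedded and $\nu_t=0$ on $\partial\Sigma$, this is an embedded $C^{2,1}$ hypersurface without boundary. We extend $\nu$, $v$ and $g$ by reflection. The extended metric is $C\eps$-Lipschitz.

Let $U\subset\Sigma^*$ be the set of points with $|A|<2$ at distance less than $1$ from $\supp v$. Given $K\ge\max\{10,s^{-2}\}$, we define on $U$
\[
k(x)=\max\Big\{K,\ \sup_{y\in\Sigma^*\setminus\{x\}}\frac{2\ip{y-x}{\nu(x)}}{|y-x|^2}\Big\},\qquad w=\frac1k,\qquad f=\log k.
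\]
The open ball of radius $w(x)$ centered at $x+w(x)\nu(x)$ is disjoint from $\Sigma^*$. The quotient above is less than $K$ when $|y-x|>2/K$. By embeddedness it is also less than $K$ when $y$ is close to $x$, locally uniformly in $x\in U$. So $k$ is locally the maximum of a compact family of uniformly $C^{1,1}$ functions, and $f$ is locally semiconvex.

If $k(x)=K$ and $0<\rho<1/K$, then $x$ is the unique point of $\Sigma^*$ nearest to $x+\rho\nu(x)$. The map $(x,\rho)\mapsto x+\rho\nu(x)$ is therefore injective on such pairs, and its Jacobian is at least $2^{-n}$. Comparing volumes, we get
\begin{equation}\label{eq:thick}
|\{k=K\}\cap\supp v|\le CKR^{n+1}.
\end{equation}

Now define the locally Lipschitz tensor
\[
a=\sum_i\xi_i\otimes\xi_i,\qquad\xi_i=(\Id+2wA)E_i,
\]
which does not depend on the choice of the $g$-orthonormal basis $E_i$. With $\delta=\eps+1/K$ and $\Gamma=1+|\nabla A|$, it satisfies
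\begin{equation}\label{eq:a}
|a-\Id|\le C\delta,\qquad|\dv a|\le C\delta(\Gamma+|\nabla f|).
\end{equation}

\begin{lemma}\label{lem:twopoint}
Almost everywhere on $\{k>K\}\cap\{v\ne0\}$ we have
\[
\ip a{\nabla^2f}\ge|A|^2+|\nabla f|^2-C\delta(\Gamma^2+|\nabla f|^2).
\]
\end{lemma}
\begin{proof}
By symmetry it suffices to consider a point $x$ with $t(x)>0$ at which $k$ has a second order expansion. Let $c=x+w\nu$. The supremum defining $k(x)$ is attained exactly at the points $y\in\Sigma^*\setminus\{x\}$ with $|y-c|=w$. For such a point write
\[
\ell=|y-x|,\qquad e=\frac{y-x}\ell,\qquad\cos\theta=\ip e\nu=\frac{k\ell}2,\qquad D=\eps(\ell+\sin\theta),
\]
with $\theta\in[0,\frac\pi2)$. Let $J$ be the reflection in $e^\perp$. Then $\nu'=J\nu=\nu-k(y-x)$ is a unit normal to $\Sigma^*$ at $y$, and $|\nu+\nu'|=2\sin\theta$. Let $A'$ be the second fundamental form at $y$ with respect to $\nu'$.

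\emph{Step 1: choice of $y$ and of the bases.} On $T_x\Sigma^*$ we have $|J\xi-\xi|\le2|\xi|\sin\theta$, so the forms $g_x$ and $g_y(J\cdot,J\cdot)$ differ by $O(D)$. Hence there are $\xi_i'\in T_x\Sigma^*$ with $\xi_i'=E_i+O(D)$ such that the $J\xi_i'$ form a $g$-orthonormal basis of $T_y\Sigma^*$. We claim that $y$ can be chosen so that
\begin{equation}\label{eq:Hy}
\sum_iA'(J\xi'_i,J\xi_i')=-F(x,\nu)+O(D).
\end{equation}
Since $|x^*-c|\ge|x-c|$, we have $t(c)\ge0$. If $t(c)>0$, then $|y^*-c|\ge|y-c|$ forces $t(y)\ge0$, and \eqref{eq:Hy} follows from \eqref{eq:minimal} at $y$. If $t(c)=0$, we choose $y=x^*$. In this case $t(x)\le w\le s^2$, so $\cos\theta=|\nu_t|<\frac12$ by \eqref{eq:notangent}. Then $D\ge\eps/2$, and \eqref{eq:Hy} holds because both the sum and $F$ are $O(\eps)$.

\emph{Step 2: the second derivative test.} The function
\[
G(\tilde x,\tilde y)=\tfrac12k(\tilde x)|\tilde y-\tilde x|^2-\ip{\tilde y-\tilde x}{\nu(\tilde x)}
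\]
is nonnegative on $U\times\Sigma^*$ and vanishes at $(x,y)$. The vanishing of its derivative in $\tilde x$ reads $\frac{\ell^2}2\nabla k=(k-A)(y-x)^\top$. Setting $Y=(\Id-wA)^{-1}\nabla f$, this becomes
\begin{equation}\label{eq:first}
(y-x)^\top=\tfrac{\ell^2}2Y,\qquad\text{so that}\quad\tan\theta=w|Y|.
\end{equation}
For $\xi,\xi'\in T_x\Sigma^*$, the second derivatives of $G$ at $(x,y)$ are
\begin{align*}
G_{xx}(\xi,\xi)&=\tfrac{\ell^2}2\nabla^2k(\xi,\xi)-2\ip{\nabla k}\xi\ip{y-x}\xi+(k-A)(\xi,\xi)\\
&\qquad-\tfrac{k\ell^2}2(kA-A^2)(\xi,\xi)+\ip{y-x}{(\nabla_\xi A)\xi},\\
G_{xy}(\xi,J\xi')&=\ip{\nabla k}\xi\ip{y-x}{J\xi'}-\ip{(k-A)\xi}{J\xi'}=-(k-A)(\xi,\xi'),\\
G_{yy}(J\xi',J\xi')&=k|\xi'|^2-A'(J\xi',J\xi'),
\end{align*}
where we used the first order condition to simplify $G_{xy}$. The Hessian of $G$ is nonnegative in the direction $(\xi,J\xi')$. Dividing by $k\ell^2/2$, we obtain
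\begin{equation}\label{eq:second}
\begin{split}
\nabla^2f(\xi,\xi)\ge{}&2\ip{\nabla f}\xi\ip Y\xi-\ip{\nabla f}\xi^2+(kA-A^2)(\xi,\xi)-w\ip Y{(\nabla_\xi A)\xi}\\
&-\frac k{2\cos^2\theta}\Big[(k-A)(\xi-\xi',\xi-\xi')+A(\xi',\xi')-A'(J\xi',J\xi')\Big].
\end{split}
\end{equation}

\emph{Step 3: taking the trace.} We sum \eqref{eq:second} over the pairs $(\xi_i,\xi'_i)$. Write $F=F(x,\nu)$, and let $\mathcal R$ denote any quantity that is $O(\delta)(\Gamma^2+|\nabla f|^2)$. Since $(kA-A^2)(\Id+2wA)^2=kA+3A^2+O(w)$, the first line of the right-hand side sums to
\[
|\nabla f|^2+kF+3|A|^2+\mathcal R.
\]
Since $\xi_i-\xi_i'=2wAE_i+O(D)$, by \eqref{eq:minimal} and \eqref{eq:Hy} the square brackets sum to
\[
4w|A|^2+2F+O\big(\delta w+D+kD^2\big).
\]
By \eqref{eq:first} we have $\cos^{-2}\theta=1+w^2|Y|^2$ and $kD/\cos\theta=\eps(2+|Y|)$. Moreover $|Y|\le2|\nabla f|$. So the second line sums to $-2|A|^2-kF+\mathcal R$. The terms $kF$ cancel, and the lemma follows.
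\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:stab}]
On $\{k=K\}$ the function $f$ attains its minimum, so $\nabla f=0$ and $\nabla^2f\ge0$ almost everywhere on this set. Take $K$ large and $\eps$ small, so that $\delta$ is small in terms of $n$ and $\delta\le\eta$. By \eqref{eq:a} and Lemma~\ref{lem:twopoint}, we can apply Lemma~\ref{lem:integrate} with $P=|A|^2\mathbf 1_{\{k>K\}}$. This yields
\[
\int_{\{k>K\}}|A|^2v^2\le(1+C\eta)\int_{\Sigma^*}|\nabla v|^2+C\eta\int_{\Sigma^*}(1+|\nabla A|^2)v^2.
\]
By \eqref{eq:thick}, the integral of $|A|^2v^2$ over $\{k=K\}$ is at most $CKR^{n+1}\sup v^2$. It remains to add the two estimates and divide by $2$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Dimensions $4\le n+1\le7$}
We show that, for a suitable $\eps=\eps(n)$,
\begin{equation}\label{eq:goal}
E\le C\big(\ind(\Sigma)+|\Sigma|\big).
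\end{equation}
This implies Theorem~\ref{thm:main}. Indeed $\int|A|^n\le E$. By \ref{S3} and Lemma~\ref{lem:boundary}, the second fundamental forms of $\Sigma$ and $\partial\Sigma$ in $\R^N$ are at most $C\sigma$, so the Betti numbers are at most $CE$ by Lemma~\ref{lem:CL} and \eqref{eq:bdryE}. Returning to the original metric only changes the coefficient of $|\Sigma|$.

Let $L\ge1$ and $\eta\in(0,1)$ be parameters, and set $R=Le^{2L}$ and $r_i=e^{-(i+1)L}$ for integers $i\ge0$. Let $\psi(s)=\cos(\pi s/2)$ for $|s|\le1$ and $\psi(s)=0$ otherwise, and define $\psi_i=\psi(L^{-1}\log\sigma-i)$. Then $\sum_i\psi_i^2=1$ and $\sum_i|\nabla\psi_i|^2\le CL^{-2}\sigma^{-2}|\nabla\sigma|^2$. Moreover,
\begin{equation}\label{eq:scale}
e^{-2L}\le r_i\sigma\le1\quad\text{on }\supp\psi_i.
\end{equation}
For $\eps\le1/(100R)$, let $\{\chi_{ij}\}_j$ be given by Lemma~\ref{lem:partition} with $\rho=Rr_i$. Note that $1/\rho\le\sigma/L$ on $\supp\psi_i$. The functions $v_{ij}=u\psi_i\chi_{ij}$, of which only finitely many are nonzero, thus satisfy
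\[
\sum_{i,j}v_{ij}^2=u^2,\qquad\sum_{i,j}|\nabla v_{ij}|^2\le|\nabla u|^2+CL^{-2}\big(\sigma^n+\sigma^{n-4}|\nabla\sigma|^2\big).
\]
Consider the numbers
\[
q_{ij}=\int\big((1+\eta)|\nabla v_{ij}|^2-|A|^2v_{ij}^2\big)+\eta\int\big(r_i^{-2}+r_i^2|\nabla A|^2\big)v_{ij}^2.
\]
By Proposition~\ref{prop:test} and \eqref{eq:scale},
\[
\sum_{i,j}q_{ij}\le-c_{TF}E+C_{TF}|\Sigma|+C\big(L^{-2}+\eta e^{4L}\big)E.
\]
We fix first $L$ and then $\eta$, in terms of $n$, so that the last term is at most $\frac12c_{TF}E$. Then we fix $\eps$ so small that Propositions~\ref{prop:test} and~\ref{prop:stab} apply and that \eqref{eq:Q} gives $Q(v_{ij})\le q_{ij}$.

By \eqref{eq:scale}, we have $|A|\le1/r_i$ and $r_i^{n-2}v_{ij}^2\le1$ on $\supp v_{ij}$. Proposition~\ref{prop:stab} therefore shows that $q_{ij}\ge-C_{AS}$ for all $i,j$. Consequently, the number $\mathcal N$ of pairs $(i,j)$ with $q_{ij}<0$ satisfies
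\[
C_{AS}\,\mathcal N\ge\tfrac12c_{TF}E-C_{TF}|\Sigma|.
\]
Sort these pairs into $2C_{PU}$ classes, according to the parity of $i$ and to the family of the ball supporting $\chi_{ij}$. Within one class the sets $\{v_{ij}\ne0\}$ are pairwise disjoint. Each lies in a chart, where $\nu$ is defined, so the sections $v_{ij}\nu$ of one class span a space on which $Q$ is negative definite. Hence $\mathcal N\le2C_{PU}\ind(\Sigma)$, which proves \eqref{eq:goal}.\qed

\subsection{Dimension $n+1=3$}
We adapt the argument of \cite{Can}. Fix a small absolute value of $\eps$. All the terms in Theorem~\ref{thm:main} are additive over components, so we may assume that $\Sigma$ is connected. Its area is bounded below in terms of $(M,g)$ by the monotonicity formula (see \cite[Corollary 4.5]{CMF}). It is thus enough to bound the left-hand side by $C(1+\ind(\Sigma)+|\Sigma|)$.

By \eqref{eq:trace} the length of $\partial\Sigma$ is at most $C|\Sigma|$. The Gauss equation, Lemma~\ref{lem:boundary} and the Gauss--Bonnet theorem then give
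\begin{equation}\label{eq:GB}
2\pi\chi(\Sigma)=-\frac12\int|A|^2+O(|\Sigma|).
\end{equation}
The total Betti number of $\Sigma$ is at most $4-\chi(\Sigma)$, and $\partial\Sigma$ has at most $2-\chi(\Sigma)$ components. So it remains to bound $\int|A|^2$.

Let $\tilde\Sigma$ be a component of the cover of $\Sigma$ given by the local choices of an orientation and a unit normal. This cover has degree at most $4$ and is trivial over each chart. On $\tilde\Sigma$ consider the measure $\mu$ with density $1+|A|^2$, of total mass $|\mu|$, and the form
\[
\mathcal E(v)=\int_{\tilde\Sigma}\big(|\nabla v|^2+C_0v^2\big)+\int_{\partial\tilde\Sigma}v^2.
\]
Let $\chi_j,B_j$ be given by Lemma~\ref{lem:partition} with $\rho=1$. For a suitable absolute constant $C_0$, the lift of $Q$ satisfies $\sum_jQ(\chi_jv)\le\mathcal E(v)-\int_{\tilde\Sigma}v^2d\mu$. Let $\phi_1,\phi_2,\dots$ be an orthonormal basis of $L^2(\mu)$ of eigenfunctions of $\mathcal E$, the first $k$ being those with eigenvalue less than $1$. The map $v\mapsto(\chi_jv)_j$ is injective, and therefore
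\[
k\le4\sum_j\ind(\Sigma\cap B_j)\le4C_{PU}\ind(\Sigma),
\]
where $\ind(\Sigma\cap B_j)$ refers to sections supported in $B_j$.

Cap off the boundary of $\tilde\Sigma$ with discs and extend the metric smoothly. This gives a closed Riemann surface, of genus $\gamma$ say, to which we extend $\mu$ by zero. Let $d=4k+2$. By Riemann--Roch, the surface admits a holomorphic map to $\mathbb{CP}^{d-1}$, of degree at most $\gamma+d-1$, whose image lies in no hyperplane. We regard it as a map $\Pi$ to the rank one orthogonal projections of $\mathbb C^d$, with the Hilbert--Schmidt norm. Its Dirichlet energy is $4\pi$ times its degree. Since hyperplane sections are $\mu$-null, the balancing theorem of \cite{BLY,BG} provides a projective transformation after which $\int_{\tilde\Sigma}\Pi\,d\mu=\frac{|\mu|}d\Id$.

The kernel $\tr(\Pi(x)\Pi(y))$ is nonnegative and has integral $|\mu|/d$ in each variable. Hence the coefficients $\Pi_i=\int_{\tilde\Sigma}\Pi\phi_i\,d\mu$ satisfy
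\[
|\Pi_i|^2=\iint\tr(\Pi(x)\Pi(y))\,\phi_i(x)\phi_i(y)\,d\mu(x)\,d\mu(y)\le\frac{|\mu|}d.
\]
As $\sum_i|\Pi_i|^2=|\mu|$, we deduce that
\[
\tfrac34|\mu|\le\sum_{i>k}|\Pi_i|^2\le\mathcal E(\Pi)\le4\pi(\gamma+d-1)+C|\Sigma|.
\]
On the other hand $\chi(\tilde\Sigma)\le2-2\gamma$, so \eqref{eq:GB} gives $4\pi(\gamma-1)\le\frac12|\mu|+C|\Sigma|$. Thus $\int|A|^2\le|\mu|\le16\pi(4k+2)+C|\Sigma|$, and Theorem~\ref{thm:main} is proved.\qed

\section{Positive Ricci curvature}\label{sec:ricci}

In this section $M$ is closed, $3\le n\le6$, and $g$ is scaled so that \eqref{eq:goal} holds. We assume $\Ric\ge\rho g$ with $\rho>0$, and we allow all constants to depend on $(M,g)$. The next lemma and \eqref{eq:goal} give $E\le C(1+\ind(\Sigma))$. Since $E$ controls the area, the total curvature and the Betti numbers, this proves Theorem~\ref{thm:ricci}. The lemma is a quantitative form of Frankel's argument \cite{Fra}.

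\begin{lemma}
For every $\eta>0$ there is $C_\eta=C_\eta(M,g)$ such that $|\Sigma|\le\eta E+C_\eta$.
\end{lemma}
\begin{proof}
Let $L\ge2$, and let $U$ be the part of the double cover of unit normals of $\Sigma$ where $\sigma<2L$. We write $C_L$ for constants that also depend on $L$, we set $\Gamma=1+|\nabla A|$, and we take $K$ large in terms of $L$ and $(M,g)$. Then $\Phi(x,s)=\exp_x(s\nu)$ is a local diffeomorphism on $U\times[0,2/K]$. By the Jacobi and Riccati equations and by minimality, $\Phi^*g=ds^2+g_s$ with
\begin{equation}\label{eq:fermi}
|g_s-g_0|\le C_Ls,\qquad|\partial_sg_s|\le C_L,\qquad|\nabla g_s|\le C_Ls\Gamma,\qquad-C_Ls\le\Delta_Ms\le0.
\end{equation}
Let $w(x)$ be the largest $s\le1/K$ with $\operatorname{dist}(\Phi(x,s),\Sigma)=s$. It is positive because $\Sigma$ is embedded. As in \eqref{eq:thick}, we have $|\{w=1/K\}|\le CK$.

Suppose that $w(x)<1/K$. The point $c=\Phi(x,w(x))$ is a cut point of $\Sigma$ which is not focal along this geodesic, so it has a second nearest point $y\ne x$ in $\Sigma$. The equation $\operatorname{dist}(\Phi(\tilde x,s),y)=s$ has nonzero derivative in $s$ at $(x,w(x))$. It therefore defines a smooth function of $\tilde x$ that touches $w$ from above at $x$. For $x$ in a compact subset of $U$, the points $y$ stay away from $x$, so these functions are uniformly $C^2$. Hence $w$ is locally semiconcave, and $f=-\log w$ is locally semiconvex.

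Assume in addition that $w$ has a second order expansion at $x$. Bend $\Sigma$ slightly away from $c$ near $y$, keeping it tangent at $y$. The distance $\beta$ from the bent hypersurface, measured along its normal geodesics, is smooth near $c$. It satisfies $\beta\ge\operatorname{dist}(\cdot,\Sigma)$, with equality at $c$. If the bending is small, the Riccati equation gives $\Delta_M\beta(c)\le-\rho w/2$. Thus $\beta(\Phi(\tilde x,w(\tilde x)))-w(\tilde x)$ has a local minimum at $x$.

At $c$, write $\nabla\beta=-\cos2\theta\,\partial_s+\sin2\theta\,e$, with $\theta\in[0,\frac\pi2)$ and $e$ a unit vector orthogonal to $\partial_s$. The first order condition gives $|dw|_{g_w}=\tan\theta$. Let $\xi_i$ be a $g_w$-orthonormal basis of $T_x\Sigma$ and let $a=\sum_i\xi_i\otimes\xi_i=g_w^{-1}$. Let $c_i$ be the image under $\tilde x\mapsto\Phi(\tilde x,w(\tilde x))$ of the geodesic of $\Sigma$ with velocity $\xi_i$. Then $c_i'=\xi_i+dw(\xi_i)\partial_s$ and $\ip{c_i'}{\nabla\beta}=dw(\xi_i)$. So the components of the $c_i'$ orthogonal to $\nabla\beta$ are orthonormal, and $\sum_i\nabla^2\beta(c_i',c_i')=\Delta_M\beta$. By \eqref{eq:fermi}, the covariant accelerations satisfy
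\[
\sum_ic_i''=\big(\ip a{\nabla^2w}-\Delta_Ms\big)\partial_s+Y,\qquad Y\perp\partial_s,\qquad|Y|\le C_L(w\Gamma+|\nabla w|).
\]
The second order condition now reads
\[
2\cos^2\theta\,\ip a{\nabla^2w}\le\Delta_M\beta+\cos2\theta\,\Delta_Ms+\sin2\theta\,|Y|\le-\frac{\rho w}2+C_Lw\sin^2\theta+\sin2\theta\,|Y|.
\]
Hence $\ip a{\nabla^2w}\le-\frac{\rho w}4+C_L(|\nabla w|^2+w\Gamma|\nabla w|)$. Since $f$ attains its minimum on $\{w=1/K\}$, we obtain almost everywhere on $U$
\[
\ip a{\nabla^2f}\ge\frac\rho4\,\mathbf 1_{\{w<1/K\}}+|\nabla f|^2-\frac{C_L}K\big(\Gamma^2+|\nabla f|^2\big).
\]
By \eqref{eq:fermi}, the other hypotheses of Lemma~\ref{lem:integrate} hold with $\delta=C_L/K$.

We apply that lemma to $v=\min\{1,(2-2\sigma/L)_+\}$, for which $\int_U|\nabla v|^2\le CL^{2-n}E$ and $\int_U\Gamma^2v^2\le CLE$. The set $\{\sigma>L/2\}$ has area at most $(2/L)^nE$. Altogether,
\[
|\Sigma|\le\big(CL^{2-n}+C_L/K\big)E+CK.
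\]
As $n\ge3$, it suffices to choose first $L$ and then $K$ large.
\end{proof}

\begin{thebibliography}{CMF24}

\bibitem[ACS18a]{ACS1} L. Ambrozio, A. Carlotto, and B. Sharp, \emph{Comparing the Morse index and the first Betti number of minimal hypersurfaces}, J. Differential Geom. 108 (2018).

\bibitem[ACS18b]{ACS2} L. Ambrozio, A. Carlotto, and B. Sharp, \emph{Index estimates for free boundary minimal hypersurfaces}, Math. Ann. 370 (2018).

\bibitem[And12]{And} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

\bibitem[BG13]{BG} L. Biliotti and A. Ghigi, \emph{Satake--Furstenberg compactifications, the moment map and $\lambda_1$}, Amer. J. Math. 135 (2013).

\bibitem[BLY94]{BLY} J.-P. Bourguignon, P. Li, and S.-T. Yau, \emph{Upper bound for the first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. 69 (1994).

\bibitem[Bre13]{Bre1} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. 211 (2013).

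\bibitem[Bre15]{Bre2} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015).

\bibitem[Can26]{Can} R. Caniato, \emph{Topology, Morse index, and area of minimal surfaces in three-manifolds}, arXiv:2609.32001.

\bibitem[CT94]{CT} S.-Y. Cheng and J. Tysk, \emph{Schr\"odinger operators and index bounds for minimal submanifolds}, Rocky Mountain J. Math. 24 (1994).

\bibitem[CL58]{CL} S.-S. Chern and R. K. Lashof, \emph{On the total curvature of immersed manifolds, II}, Michigan Math. J. 5 (1958).

\bibitem[CKM17]{CKM} O. Chodosh, D. Ketover, and D. Maximo, \emph{Minimal hypersurfaces with bounded index}, Invent. Math. 209 (2017).

\bibitem[CMF24]{CMF} S. Cordero-Misteli and G. Franz, \emph{Estimating the Morse index of free boundary minimal hypersurfaces through covering arguments}, J. Reine Angew. Math. 807 (2024).

\bibitem[Ede16]{Ede} N. Edelen, \emph{Convexity estimates for mean curvature flow with free boundary}, Adv. Math. 294 (2016).

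\bibitem[EM08]{EM} N. Ejiri and M. Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. 1 (2008).

\bibitem[EG92]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem[Fra66]{Fra} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).

\bibitem[GNY04]{GNY} A. Grigor'yan, Y. Netrusov, and S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surv. Differ. Geom. 9 (2004).

\bibitem[HS85]{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

\bibitem[HLW26]{HLW} H. Hong, H. Li, and G. Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem[Lau11]{Lau} F. Laudenbach, \emph{A Morse complex on manifolds with boundary}, Geom. Dedicata 153 (2011).

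\bibitem[Nev14]{Nev} A. Neves, \emph{New applications of min-max theory}, Proceedings of the ICM, Seoul, 2014.

\bibitem[Oku74]{Oku} M. Okumura, \emph{Hypersurfaces and a pinching problem on the second fundamental tensor}, Amer. J. Math. 96 (1974).

\bibitem[PT83]{PT} C.-K. Peng and C.-L. Terng, \emph{The scalar curvature of minimal hypersurfaces in spheres}, Math. Ann. 266 (1983).

\bibitem[Ros06]{Ros} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. 74 (2006).

\bibitem[Sam69]{Sam} H. Samelson, \emph{Orientability of hypersurfaces in $\R^n$}, Proc. Amer. Math. Soc. 22 (1969).

\bibitem[Sav10]{Sav} A. Savo, \emph{Index bounds for minimal hypersurfaces of the sphere}, Indiana Univ. Math. J. 59 (2010).

\bibitem[SSY75]{SSY} R. Schoen, L. Simon, and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975).

\bibitem[Sha17]{Sha} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).

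\bibitem[Sim68]{Sim} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968).

\bibitem[Son23]{Son} A. Song, \emph{Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces}, Duke Math. J. 172 (2023).

\end{thebibliography}

\end{document}
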